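\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\A{\mathbb{A}}
\def\Sp{\mathbb{S}^{n-1}}
\def\cD{\mathcal{D}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cT{\mathcal{T}}
\def\e{\varepsilon}
\def\tr{\operatorname{tr}}
\def\dv{\operatorname{div}}

\begin{document}
\title[Extension Problems for Anisotropic Nonlocal Operators]{Caffarelli--Silvestre Extensions and Sharp Trace Inequalities for Anisotropic Nonlocal Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which translation invariant nonlocal operators on $\R^n$ are Dirichlet-to-Neumann maps of translation invariant elliptic equations in divergence form. Any number of extension variables is allowed. First, we show that a symmetric L\'evy operator whose kernel is bounded below by that of a fractional Laplacian has an elliptic extension if and only if the kernel is lower semicontinuous. Second, we show that a symmetric stable operator has a uniformly elliptic extension if and only if its kernel is positive and real analytic. In both cases two extension variables and smooth coefficients suffice. Finally, for positive analytic stable kernels we obtain a scale invariant extension formula and a sharp trace inequality.
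\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and statement of results}

Let $s\in(0,1)$. By the theorem of Caffarelli and Silvestre \cite{CS1}, whose probabilistic form goes back to \cite{MO}, the bounded solution of
\[
\dv(y^{1-2s}\nabla U)=0\ \text{ in }\R^n\times(0,\infty),\qquad U(\cdot,0)=f,
\]
satisfies
\begin{equation}\label{CS}
-\lim_{y\to0}y^{1-2s}\partial_yU=d_s(-\Delta)^sf,\qquad d_s=2^{1-2s}\frac{\Gamma(1-s)}{\Gamma(s)}.
\end{equation}
Equivalently, $d_s\int f(-\Delta)^sf\,dx$ is the least weighted Dirichlet energy of an extension of $f$.

The regularity theory of nonlocal equations deals with the much larger class of operators
\begin{equation}\label{L}
Lf(x)=\frac12\int_{\R^n}\big(2f(x)-f(x+h)-f(x-h)\big)\,d\nu(h),
\end{equation}
where $\nu$ is a nonzero even measure on $\R^n\setminus\{0\}$ with $\int\min(1,|h|^2)\,d\nu<\infty$. The symbol of $L$ is
\[
\psi(\xi)=\int(1-\cos h\cdot\xi)\,d\nu(h).
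\]
The standard examples are the operators of \cite{CS2}, for which $\nu$ has a density comparable to $|h|^{-n-2s}$, and the \emph{stable} operators \cite{RS}, for which $d\nu=t^{-1-2s}dt\,d\mu(\sigma)$ in polar coordinates $h=t\sigma$. The measure $\mu$ on $\Sp$ is called the spectral measure. No analogue of \eqref{CS} has been available for these classes, and their theory has been developed by other means; see for instance \cite{CRS}. This raises the question of which operators \eqref{L} have a local extension at all.

Extensions are known for fractional powers and other functions of second order operators \cite{ST,AH}. For isotropic operators and one extension variable, Krein's theory of strings gives a complete answer.

\begin{theorem}[Kwa\'snicki--Mucha \cite{KM}]\label{KM}
The Dirichlet-to-Neumann maps of the equations $\partial_y^2U+a(dy)\Delta_xU=0$ in $\R^n\times(0,R)$, where $a$ is a locally finite nonnegative measure on $[0,R)$, are exactly the complete Bernstein functions of $-\Delta$.
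\end{theorem}

Kwa\'snicki \cite{Kw} treated nonsymmetric equations in the half-plane, and showed that for $n=1$ their Dirichlet-to-Neumann maps are the operators with completely monotone kernels. To our knowledge there is no characterization for anisotropic operators in dimension $n\ge2$.

Here the half-space is too small. For the equation $\partial_y(C(y)\partial_yU)+\dv_x(A(y)\nabla_xU)=0$, each direction $\xi$ gives a string with mass $\langle A(y)\xi,\xi\rangle dy$ and a length element independent of $\xi$. If the symbol is stable, the uniqueness part of Krein's theorem forces this mass to be $\psi(\xi)^{1/s}$ times a fixed measure. So $\psi^{1/s}$ is a quadratic form, and $L$ is the fractional Laplacian in suitable linear coordinates. We therefore allow several extension variables.

An \emph{elliptic extension problem} consists of an open set $Y\subset\R^m$, a nonempty closed set $\Gamma\subset\partial Y$, and a measurable field
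\[
\A(y)=\begin{pmatrix}A(y)&D(y)^T\\ D(y)&C(y)\end{pmatrix},\qquad y\in Y,
\]
of positive definite real symmetric matrices on $\R^n\times\R^m$, with $\A$ and $\A^{-1}$ locally bounded. It stands for the equation $\dv(\A(y)\nabla U)=0$ in $\R^n\times Y$, with $U(x,y)=f(x)$ for $y\in\Gamma$ and the natural boundary condition elsewhere. Put $v=\tr A$, and let $\cH$ be the space of complex valued $\varphi\in H^1_{\rm loc}(Y)$ with
\[
\|\varphi\|^2=\int_Y\big(\langle C\nabla\varphi,\nabla\varphi\rangle+v|\varphi|^2\big)\,dy<\infty .
\]
We require that the set $\cD$ of $\varphi\in\cH$ equal to $1$ near $\Gamma$ be nonempty. For $\zeta\in\mathbb C^n$ set
\[
E_\zeta(\varphi,u)=\int_Y\A\,(i\zeta\varphi,\nabla\varphi)\cdot(-i\zeta\bar u,\nabla\bar u)\,dy,
\qquad E_\zeta(\varphi)=E_\zeta(\varphi,\varphi).
\]
The \emph{Dirichlet-to-Neumann map} is defined by the Dirichlet principle. It is the Fourier multiplier with symbol
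\[
\Lambda(\xi)=\inf_{\varphi\in\cD}E_\xi(\varphi),\qquad\xi\in\R^n .
\]
If $\Lambda=\psi$, we call the problem an elliptic extension of $L$. It is \emph{uniformly elliptic} if $w(y)I\le\A(y)\le Mw(y)I$ for some scalar weight $w$ and some constant $M$, as is the case in \eqref{CS}.

Our first result shows that complete monotonicity plays no role once there are two extension variables.

\begin{theorem}\label{th1}
Let $n\ge1$ and let $L$ be given by \eqref{L}.
\begin{enumerate}
\item If $L$ has an elliptic extension, then $\nu$ has an everywhere positive, lower semicontinuous density.
\item Conversely, suppose that $\nu$ has a lower semicontinuous density $K$ with $K(x)\ge c|x|^{-n-2s}$ for some $c>0$ and $s\in(0,1)$. Then $L$ has an elliptic extension in which $Y$ is a rectangle in $\R^2$, $\Gamma$ is a pair of opposite sides, and $\A\in C^\infty(Y)$.
\end{enumerate}
\end{theorem}

Lower semicontinuous functions are allowed to take the value $+\infty$. Thus an operator in the class of \cite{CS2} has an elliptic extension exactly when its kernel agrees almost everywhere with a lower semicontinuous function. For $n\ge2$, the operator $\sum_i(-\partial_i^2)^s$ has none, for any $m$.

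Our second result characterizes uniform ellipticity for stable operators. Let $\cP$ be the cone of positive definite $n\times n$ matrices, and write $y=(r\cos\theta,r\sin\theta)$ on the upper half-plane $\R^2_+$.

\begin{theorem}\label{th2}
Let $n\ge2$ and let $L$ be a stable operator of order $2s$. The following are equivalent.
\begin{enumerate}
\item[(a)] $L$ has a uniformly elliptic extension, for some $m$.
\item[(b)] The spectral measure has a strictly positive, real analytic density.
\item[(c)] $\psi(\xi)=\sum_{j=1}^\infty\langle B_j\xi,\xi\rangle^s$, where the matrices $B_j\in\cP$ have bounded condition numbers.
\item[(d)] $L$ has an extension with $Y=\R^2_+$, $\Gamma=\{0\}$ and
\[
\A(y)=r^{-2s}\omega(\theta)\begin{pmatrix}B(\theta)&0\\0&I_2\end{pmatrix},
\]
where $\omega$ and $B$ are smooth on $(0,\pi)$, $\omega$ is positive and integrable, and $M^{-1}I\le B\le I$ for some $M$.
\end{enumerate}
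\end{theorem}

No homogeneity of the extension is assumed in (a), whereas the extension in (d) is scale invariant. It gives the following version of \eqref{CS}.

\begin{theorem}\label{th3}
Let $L,\omega,B$ be as in Theorem \ref{th2}(d), and let $f$ be a real Schwartz function. There is a smooth solution $U$ of
\begin{equation}\label{pde}
\partial_r^2U+\frac{1-2s}{r}\partial_rU+\frac1{r^2\omega}\partial_\theta(\omega\,\partial_\theta U)+\dv_x(B\nabla_xU)=0\quad\text{in }\R^n\times\R^2_+
\end{equation}
such that $U\to f$ in $L^2(dx\,\omega d\theta)$ as $r\to0$, and
\[
Lf=-\lim_{r\to0}r^{1-2s}\int_0^\pi\partial_rU\,\omega\,d\theta\quad\text{in }L^2(\R^n).
\]
Moreover, every real $V\in H^1_{\rm loc}(\R^n\times\R^2_+)$ with trace $f$ in the same sense satisfies
\[
\int_{\R^n}fLf\,dx\le\int_{\R^n\times\R^2_+}\big(\langle B\nabla_xV,\nabla_xV\rangle+|\nabla_yV|^2\big)\,r^{-2s}\omega\,dx\,dy,
\]
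with equality if and only if $V=U$.
\end{theorem}

The weight $\omega$ that we construct is not bounded away from zero as $\theta\to\pi$. We do not know whether it can always be chosen comparable to $1$, which would place the equation in the setting of \cite{DFM}. For such weights we prove only an approximation statement, in Remark \ref{A2}.

The constructions draw on three earlier ideas. Thin conductors produce jump terms in homogenization limits; see Mosco \cite{Mo} and Camar-Eddine and Seppecher \cite{CES}. Joining half-lines at one point superposes their excursion laws, as in Walsh's diffusion \cite{Wa}. Finally, a mean value property can turn an integral into a countable sum, as in Wolff's series \cite{Wo}. We need exact equality for a connected elliptic problem, and coupling the pieces always changes the symbol. We show that each such change can be absorbed by pieces that have not yet been attached.

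The paper is organized as follows. Section \ref{s2} contains preliminaries. Section \ref{s3} proves a formula for the kernel of an arbitrary Dirichlet-to-Neumann map. Section \ref{s4} describes the gluing procedure. Theorems \ref{th1}, \ref{th2} and \ref{th3} are proved in Sections \ref{s5}, \ref{s6} and \ref{s7}.

\section{Preliminaries}\label{s2}

\subsection{The energy space}
Let $\cH_0$ be the closure in $\cH$ of the functions that vanish near $\Gamma$. Fix $\chi\in\cD$; by truncation we may assume $0\le\chi\le1$. The closure of $\cD$ is $\chi+\cH_0$. If $u\in c\chi+\cH_0$ is real and $c\ge0$, then its negative part $u_-$ lies in $\cH_0$, since it is a weak limit of functions vanishing near $\Gamma$. For real $\xi$ the triangle inequality gives
\begin{equation}\label{basic}
E_\xi(\varphi)\le2(1+|\xi|^2)\|\varphi\|^2,\qquad
\|\varphi\|^2\le2E_\xi(\varphi)+(1+2|\xi|^2)\int_Yv|\varphi|^2 .
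\end{equation}
Separating real and imaginary parts, we also find
\begin{equation}\label{dia}
E_\xi(\varphi)\ge E_0(|\varphi|),\qquad E_\xi(u)=E_0(u)+\int_Y\langle A\xi,\xi\rangle u^2\quad\text{for real }u .
\end{equation}

\begin{lemma}\label{holo}
Suppose that
\begin{equation}\label{sector}
v(y)|\xi|^2\le M\,\A(y)(\xi,\eta)\cdot(\xi,\eta)\qquad(y\in Y,\ \xi\in\R^n,\ \eta\in\R^m).
\end{equation}
Then $\Lambda$ extends holomorphically to $\{|\operatorname{Im}\zeta|<\delta|\operatorname{Re}\zeta|\}$, where $\delta>0$ depends only on $M$, and $|\Lambda(\zeta)|\le\frac92\Lambda(\operatorname{Re}\zeta)$ there.
\end{lemma}

\begin{proof}
Let $\xi=\operatorname{Re}\zeta\ne0$. By \eqref{sector}, $|\xi|^2\int v|\varphi|^2\le ME_\xi(\varphi)$. Hence $E_\xi^{1/2}$ is an equivalent norm on $\cH$, and
\[
|E_\zeta(\varphi,u)-E_\xi(\varphi,u)|\le(2\delta\sqrt M+\delta^2M)\,E_\xi(\varphi)^{1/2}E_\xi(u)^{1/2}.
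\]
Choose $\delta$ so that the constant equals $\frac12$. By the Lax--Milgram lemma there is a unique $\varphi_\zeta\in\chi+\cH_0$ with $E_\zeta(\varphi_\zeta,u)=0$ for all $u\in\cH_0$, and it is holomorphic in $\zeta$. The extension is
\[
\Lambda(\zeta)=E_\zeta(\varphi_\zeta,\chi)=E_\zeta(\varphi_\zeta)=E_\zeta(\varphi_\zeta,\varphi_\xi).
\]
The bound follows from $\frac12E_\xi(\varphi_\zeta)\le|\Lambda(\zeta)|\le\frac32E_\xi(\varphi_\zeta)^{1/2}\Lambda(\xi)^{1/2}$.
\end{proof}

\subsection{Symbols and kernels}
For a function $K$ write $\psi_K(\xi)=\int(1-\cos x\cdot\xi)K(x)\,dx$. For an even real function $e\in C^\infty(\R^n\setminus\{0\})$ put
\[
[e]=\max_{|\alpha|\le n+2}\ \sup_{\xi\ne0}\ |\xi|^{|\alpha|-2s}|\partial^\alpha e(\xi)| .
\]

\begin{lemma}\label{kern}
If $[e]<\infty$, then $e=\psi_\kappa$ for an even function $\kappa$ which is continuous on $\R^n\setminus\{0\}$ and satisfies $|\kappa(x)|\le C_{n,s}[e]\,|x|^{-n-2s}$.
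\end{lemma}

\begin{proof}
Write $e=\sum_{l\in\mathbb Z}e_l$ using a radial dyadic partition of unity. Since $e_l(0)=0$, we have $e_l=\psi_{\kappa_l}$, where $-\kappa_l$ is the inverse Fourier transform of $e_l$. Integration by parts gives
\[
|\kappa_l(x)|\le C[e]\,2^{l(n+2s)}(1+2^l|x|)^{-n-2}.
\]
Now sum over $l$.
\end{proof}

\subsection{Spherical harmonics}
Let $n\ge2$ and $a=\frac{n-1}2$. By the Funk--Hecke formula, the integral operator on $\Sp$ with kernel $Q((\sigma\cdot\sigma')^2)$ acts on harmonics of degree $2j$ as a dimensional constant times
\[
q_j=\int_0^1Q(\tau)\,p_j(\tau)\,\tau^{-1/2}(1-\tau)^{a-1}d\tau .
\]
Here $p_j$ is the Jacobi polynomial for this weight, normalized by $p_j(1)=1$. For the kernels used below, Rodrigues' formula and integration by parts give
\begin{equation}\label{FH}
q_j=\frac1{(a)_j}\int_0^1Q^{(j)}(\tau)\,\tau^{j-1/2}(1-\tau)^{j+a-1}d\tau ,
\end{equation}
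where $(a)_j=a(a+1)\cdots(a+j-1)$. We also recall that a distribution on $\Sp$ is real analytic if and only if the sup norms of its spherical harmonic components decay exponentially \cite{Se}.

\subsection{Completely monotone functions}
A smooth function $g$ on an open convex cone in a Euclidean space is completely monotone if $(-1)^k\partial_{\Theta_1}\cdots\partial_{\Theta_k}g\ge0$ for all $k\ge0$ and all $\Theta_i$ in the cone. By the Bernstein--Hausdorff--Widder--Choquet theorem, such a function is the Laplace transform of a unique positive measure on the closed dual cone; see \cite[Theorem 2.2]{SS}.

\section{The kernel of a Dirichlet-to-Neumann map}\label{s3}

\begin{proposition}\label{nec}
For every elliptic extension problem, $\Lambda=\Lambda(0)+\psi_K$, where $K\ge0$ is even and lower semicontinuous, and is either identically zero or everywhere positive. In particular $\Lambda$ is continuous.
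\end{proposition}

\begin{proof}
For $t>0$ let
\[
\Lambda^t(\xi)=\inf_{\varphi\in\cD}\Big(E_\xi(\varphi)+t\int_Yv|\varphi|^2\Big).
\]
By \eqref{basic} this form is coercive. Its minimizer $\varphi_{\xi,t}\in\chi+\cH_0$ depends smoothly on $(\xi,t)$. It satisfies $\varphi_{-\xi,t}=\overline{\varphi_{\xi,t}}$ and $\|\varphi_{\xi,t}\|\le C_t(1+|\xi|^2)$. Also $\partial_t\Lambda^t(\xi)=\int v|\varphi_{\xi,t}|^2$, and $\Lambda^t\downarrow\Lambda$ as $t\downarrow0$.

Testing with $(1-\eta)\chi$, where $\eta\in C_c^\infty(Y)$ increases to $1$, shows that $\Lambda^t(0)=o(t)$ as $t\to\infty$. By \eqref{dia},
\[
0\le\Lambda^t(\xi)-\Lambda^t(0)\le|\xi|^2\int_Yv\,\varphi_{0,t}^2\le|\xi|^2\,\frac{\Lambda^t(0)}t\longrightarrow0 .
\]
Therefore
\begin{equation}\label{tint}
\Lambda(\xi)-\Lambda(0)=\int_0^\infty\!\!\int_Yv\,\big(\varphi_{0,t}^2-|\varphi_{\xi,t}|^2\big)\,dy\,dt .
\end{equation}

We next identify $\varphi_{\xi,t}$ as the Fourier transform of a Poisson kernel. Let $f_\e>0$ be the Gaussian with $\hat f_\e=e^{-\e|\xi|^2}$, and define a real function $U_\e$ by $\hat U_\e(\xi,\cdot)=\hat f_\e(\xi)\varphi_{\xi,t}$. By Plancherel's theorem,
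\[
\int_{\R^n\times Y}\big(\A\nabla U_\e\cdot\nabla W+tvU_\e W\big)=0
\]
for all $W\in L^2(\R^n;\cH_0)$ with $\nabla_xW\in L^2(v\,dx\,dy)$. Since $U_\e(x,\cdot)\in f_\e(x)\chi+\cH_0$, we may take $W=(U_\e)_-$. This gives $U_\e\ge0$.

For $0\le\eta\in C_c(Y)$, the nonnegative function $\int U_\e\eta\,dy$ has Fourier transform $\hat f_\e(\xi)\int\varphi_{\xi,t}\eta\,dy$. So its integral is $\int\varphi_{0,t}\eta\,dy$, and the $U_\e$ are bounded in $L^1_{\rm loc}$. By the De Giorgi--Nash--Moser estimates \cite[Chapter 8]{GT}, a subsequence converges locally uniformly as $\e\to0$ to a continuous solution $P_t\ge0$ of $\dv(\A\nabla P_t)=tvP_t$. L\'evy's continuity theorem gives $\hat P_t(\xi,y)=\varphi_{\xi,t}(y)$ for each $\xi$ and almost every $y$. This determines $P_t$, and the same compactness then shows that $P_t$ is continuous in $t$.

By Tonelli's theorem, \eqref{tint} becomes $\Lambda-\Lambda(0)=\psi_K$ with
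\[
K(x)=\int_0^\infty\!\!\int_Y\int_{\R^n}v(y)\,P_t(x+x',y)\,P_t(x',y)\,dx'\,dy\,dt .
\]
Fatou's lemma shows that $K$ is lower semicontinuous. If $K\not\equiv0$, then $P_t\not\equiv0$ for a set of $t$ of positive measure. For these $t$, Harnack's inequality makes $P_t$ positive on the product of $\R^n$ with a component of $Y$. Hence $K>0$ everywhere. Since $\Lambda$ is locally bounded, $\int\min(1,|x|^2)K<\infty$, so $\Lambda$ is continuous.
\end{proof}

\section{Chains of one-dimensional problems}\label{s4}

We use two kinds of extension problem, with $\theta$ ranging over an interval $J\subset(0,\pi)$.

In the \emph{conic} case, $Y$ is the sector $\{r>0,\ \theta\in J\}$, $\Gamma=\{0\}$, and
\begin{equation}\label{conic}
E_\xi(\varphi)=\int_J\int_0^\infty\big(|\varphi_r|^2+r^{-2}|\varphi_\theta|^2+\langle B\xi,\xi\rangle|\varphi|^2\big)\,r^{1-2s}\,dr\,\omega\,d\theta .
\end{equation}
The parameter is $z=B\in\cP$, with $\tr B=1$.

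In the \emph{flat} case, $Y=(0,1)\times J$, $\Gamma=\{0,1\}\times\bar J$, and
\begin{equation}\label{flat}
E_\xi(\varphi)=\int_J\int_0^1\big(|\varphi_r+i\beta(r)(h\cdot\xi)\varphi|^2+|\varphi_\theta|^2+\e^2b(r)|\xi|^2|\varphi|^2\big)\,dr\,\omega\,d\theta .
\end{equation}
The parameter is $z=(h,\e)\in\R^n\times(0,\infty)$. Here $\beta\in C_c^\infty(\frac13,\frac23)$ is a fixed real function with $\int\beta=1$, and $b(r)=r^N(1-r)^N$, where the integer $N\ge1$ is so large that $s_0:=\frac1{N+2}<s$.

In both cases $\omega>0$ and $z$ are smooth functions of $\theta$. If they are constant, the symbol is $\ell(z;\xi)\int_J\omega$, where $\ell(z;\xi)$ is the infimum of the inner integral over admissible functions of $r$ alone. By \eqref{CS}, $\ell(B;\xi)=d_s\langle B\xi,\xi\rangle^s$ in the conic case.

Fix $0=\theta_1<\theta_1'<\theta_2<\theta_2'<\cdots\to\pi$. A \emph{chain} is built as follows. On the $j$th \emph{room} $[\theta_j,\theta_j']$, the parameter is a constant $z_j$, and $\omega$ is a constant with integral $c_j>0$. We call $c_j$ the mass of the room. On the $j$th \emph{passage} $[\theta_j',\theta_{j+1}]$, the parameter moves along the segment from $z_j$ to $z_{j+1}$ in a fixed smooth way, and $\omega$ is any smooth positive interpolation with integral at most $\eta_j\le2^{-j}$. Let $\Lambda_j$ be the symbol for $J=(0,\theta_j')$, and put $\Lambda_0=0$.

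A \emph{test function} is a Lipschitz function with bounded support which equals $1$ near $\Gamma$. On a finite chain $\omega$ is bounded above and below. So, by cutting off and mollifying, test functions suffice to compute $\Lambda_j$.

We attach to each room a real test function $\chi_j(r)$. In the conic case it is one fixed function. In the flat case it is $1$ if $|h_j|\le1$, and otherwise it is a fixed test function vanishing on $[\frac14,\frac34]$. Let $n_j$ be the squared norm of $\chi_j$ on the $j$th room. Then
\begin{equation}\label{nj}
n_j\le Cc_j\ \ \text{(conic)},\qquad n_j\le Cc_j\big(\min(1,|h_j|^2)+\e_j^2\big)\ \ \text{(flat)}.
\end{equation}

\begin{lemma}\label{glue}
\leavevmode
\begin{enumerate}
\item The error $e_j=\Lambda_{j+1}-\Lambda_j-c_{j+1}\ell(z_{j+1};\cdot)$ is nonnegative. It tends to zero pointwise as $\eta_j\to0$, when all other data are fixed.
\item There are numbers $\eta_j^*>0$, depending only on the chain over $(0,\theta_j')$ and on $z_{j+1}$, with the following property. Suppose that $\eta_j\le\eta_j^*$ for all $j$, that $\sum n_j<\infty$, and that $\Lambda_j$ converges pointwise to a continuous function $\psi$. Then the infinite chain is an elliptic extension problem with symbol $\psi$.
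\end{enumerate}
\end{lemma}

\begin{proof}
(1) Restricting a competitor to $(0,\theta_j')$ and to the new room gives $e_j\ge0$. Conversely, take test functions on these two pieces and interpolate linearly in $\theta$ across the passage. The result is a test function. Its energy and squared norm in the passage are at most $C\eta_j$, with $C$ independent of the choice of $\omega$ there. Taking near minimizers proves (1).

(2) Let $\xi_1,\xi_2,\dots$ be dense in $\R^n$. For $i\le j$ choose a test function $\varphi_{j,i}$ over $(0,\theta_j')$ with $E_{\xi_i}(\varphi_{j,i})\le\Lambda_j(\xi_i)+2^{-j}$. Choose $\eta_j^*$ so that the interpolations from each of $\chi_j,\varphi_{j,1},\dots,\varphi_{j,j}$ to $\chi_{j+1}$ have squared norm at most $2^{-j}$ in the $j$th passage.

Continue $\varphi_{j,i}$ by $\chi_l$ in each room $l>j$, and by interpolation in the passages. This gives an element of $\cD$ for the infinite chain. By restriction and \eqref{basic}, the symbol $\Lambda$ of the infinite chain satisfies
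\[
\Lambda_j(\xi_i)\le\Lambda(\xi_i)\le\Lambda_j(\xi_i)+2^{-j}+2(1+|\xi_i|^2)\sum_{l\ge j}(2^{-l}+n_{l+1}).
\]
Letting $j\to\infty$ gives $\Lambda(\xi_i)=\psi(\xi_i)$. Since $\Lambda$ is continuous by Proposition \ref{nec}, $\Lambda=\psi$.
\end{proof}

From now on we always take $\eta_j\le\eta_j^*$.

\section{Elliptic extensions: Proof of Theorem \ref{th1}}\label{s5}

Part (1) follows from Proposition \ref{nec}, because a symbol determines its L\'evy measure. For part (2) we use flat chains.

\begin{lemma}\label{flaterr}
For a flat chain, $[\Lambda_j]<\infty$, and $[e_j]\to0$ as $\eta_j\to0$.
\end{lemma}

\begin{proof}
We have $v=\omega(\beta^2|h|^2+n\e^2b)$ and $\beta^2\le Cb$. So on a finite chain \eqref{sector} holds with a constant that depends only on the parameters of the rooms.

Testing with $1$ bounds the symbol by $C|\xi|^2$. For large $|\xi|$ we test with
\[
\big(1-d^{-1}\min(r,1-r)\big)_+,\qquad d=|\xi|^{-2s_0},
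\]
and get the bound $C(d^{-1}+|\xi|^2d^{N+1})\le C'|\xi|^{2s_0}$. By Lemma \ref{holo}, the functions $\Lambda_j$ and $e_j$ are holomorphic in a complex conic neighborhood of $\R^n\setminus\{0\}$, and are bounded there by $C\min(|\zeta|^2,|\zeta|^{2s_0})$. Neither the neighborhood nor $C$ depends on $\eta_j$. Cauchy's estimates give
\[
|\xi|^{|\alpha|-2s}|\partial^\alpha e_j(\xi)|\le C_\alpha\min\big(|\xi|^{2-2s},|\xi|^{2s_0-2s}\big),
\]
and the same bound for $\Lambda_j$. The right side tends to zero as $\xi\to0$ and as $\xi\to\infty$. On compact subsets of $\R^n\setminus\{0\}$, these bounds and Lemma \ref{glue}(1) imply that $e_j\to0$ with all derivatives.
\end{proof}

Write $\|K\|_*=\int\min(1,|x|^2)|K(x)|\,dx$.

\begin{lemma}\label{flatapp}
Let $g\in C_c^\infty(\R^n\setminus\{0\})$ be even, nonnegative and nonzero, and let $\delta>0$. There are finitely many $c_i>0$ and $h_i\ne0$, and a number $0<\e\le\min_i\min(1,|h_i|)$, such that
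\[
\Big[\psi_g-\sum_ic_i\,\ell(h_i,\e;\cdot)\Big]<\delta,\qquad\sum_ic_i\min(1,|h_i|^2)\le\|g\|_* .
\]
\end{lemma}

\begin{proof}
We first compute $\ell$. Let $u$ solve $u''=tbu$ with $u(0)=1$ and $u(1)=0$, and put $T(t)=-u'(1)$. Multiplication by $\exp(ih\cdot\xi\int_0^r\beta)$ removes the term containing $\beta$ from \eqref{flat}, and changes the boundary values to $1$ and $e^{ih\cdot\xi}$. With $t=\e^2|\xi|^2$, the minimizer is then $u(r)+e^{ih\cdot\xi}u(1-r)$. Its energy is $-2u'(0)-2T(t)\cos h\cdot\xi$. Hence
\begin{equation}\label{wire}
\ell(h,\e;\xi)=\ell(0,1;\e\xi)+2T(\e^2|\xi|^2)(1-\cos h\cdot\xi).
\end{equation}

Let $\tilde u$ solve the same equation with $\tilde u(0)=0$ and $\tilde u'(0)=1$. Constancy of the Wronskian gives $1/T(t)=\tilde u(1)$. This is an entire function of $t$ of order at most $\frac12$, equal to $1$ at $t=0$. So
\[
T(t)=\prod_{l=1}^\infty(1+t/t_l)^{-1},
\]
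where the $t_l>0$ are the Dirichlet eigenvalues of $-b^{-1}\partial_r^2$. In particular $T(|\xi|^2)$ is a Schwartz function, and $[1-T(|\cdot|^2)]<\infty$. Also $[\ell(0,1;\cdot)]<\infty$, by Lemma \ref{flaterr} applied to a single room.

By \eqref{wire},
\[
\frac12\int\ell(h,\e;\xi)g(h)\,dh-\psi_g(\xi)=\frac12\,\ell(0,1;\e\xi)\int g-\big(1-T(\e^2|\xi|^2)\big)\psi_g(\xi).
\]
We have $[e(\e\,\cdot)]=\e^{2s}[e]$ and $|\partial^\alpha\psi_g|\le C_\alpha|\xi|^{-|\alpha|}$. So the right side has norm $O(\e^{2s})$. Fix $\e$ small. By \eqref{wire}, the map $h\mapsto\ell(h,\e;\cdot)$ is continuous for the norm $[\,\cdot\,]$. It remains to replace the measure $\frac12g\,dh$ by a fine Riemann sum with nodes in the support of $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}(2)]
Replacing $K(x)$ by $\max(K(x),K(-x))$, we may assume that $K$ is even. We attach rooms in finite batches. At the end of each batch we will have $\psi-\Lambda_j=\psi_{K_j}$, where $K_j$ is even, lower semicontinuous on $\R^n\setminus\{0\}$, and bounded below by a positive multiple of $|x|^{-n-2s}$. This holds for $j=0$ with $K_0=K$.

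Given $K_j$, lower semicontinuity provides an even $g\in C_c^\infty(\R^n\setminus\{0\})$ with
\[
0\le g\le\tfrac34K_j,\qquad\|g\|_*\ge\tfrac12\|K_j\|_* .
\]
Attach the rooms given by Lemma \ref{flatapp} one at a time. By Lemma \ref{flaterr}, the passages can be chosen successively so that the resulting symbol is $\Lambda_{j'}=\Lambda_j+\psi_g+e$, with $[e]$ as small as we wish. Write $e=\psi_\kappa$ as in Lemma \ref{kern}. For small $[e]$ we have $|\kappa|\le\frac18K_j$. Then $K_{j'}=K_j-g-\kappa$ is even and lower semicontinuous, and
\[
K_{j'}\ge\tfrac18K_j,\qquad\|K_{j'}\|_*\le\tfrac58\|K_j\|_* .
\]
This completes the inductive step.

The norms $\|K_j\|_*$ decay geometrically from batch to batch. Since $\Lambda_j$ is increasing, it follows that $\Lambda_j\to\psi$ pointwise. By \eqref{nj} and Lemma \ref{flatapp}, the sum of the $n_l$ over a batch is at most $C\|K_j\|_*$. So $\sum n_l<\infty$, and Lemma \ref{glue}(2) gives the required extension on $(0,1)\times(0,\pi)$.
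\end{proof}

\section{Uniformly elliptic extensions: Proof of Theorem \ref{th2}}\label{s6}

The preceding argument gives no control of the ellipticity ratio from one batch to the next. To keep the ratio bounded, we represent the remainder by a density on a fixed set of matrices. For a measure or function $\varrho$ on $\cP$ put
\[
\cT\varrho(\xi)=\int\langle B\xi,\xi\rangle^s\,d\varrho(B).
\]
Functions are integrated against the Riemannian measure $dB$ of the standard complete metric on $\cP$, which is invariant under $B\mapsto gBg^T$ for $g\in GL(n,\R)$.

\subsection{Analytic kernels}

\begin{lemma}\label{anal}
If (b) holds, then $\psi=\cT\varrho$ for a positive measure $\varrho$ with compact support in $\cP$.
\end{lemma}

\begin{proof}
Let $\gamma=\frac n2+s$. By a linear change of variables, the kernel with symbol $\langle B\xi,\xi\rangle^s$ is a positive multiple of $\langle B^{-1}x,x\rangle^{-\gamma}$. Take $B^{-1}=I-t\sigma\sigma^T$ with $0<t<1$. It then suffices to write the spectral density $k$ as
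\begin{equation}\label{deconv}
k(\sigma')=C_t\int_{\Sp}\big(1-t(\sigma\cdot\sigma')^2\big)^{-\gamma}g_t(\sigma)\,d\sigma,\qquad g_t>0,
\end{equation}
for one value of $t$. Here $C_t$ normalizes the kernel to have integral one.

Let $\mathbb E_t$ denote expectation for the probability measure on $(0,1)$ proportional to $\tau^{-1/2}(1-\tau)^{a-1}(1-t\tau)^{-\gamma}d\tau$. By \eqref{FH}, the eigenvalue of the operator in \eqref{deconv} in degree $2j$ is
\[
m_j(t)=\mathbb E_t\,p_j=\frac{(\gamma)_j}{(a)_j}\,\mathbb E_tZ^j>0,\qquad Z=\frac{t\tau(1-\tau)}{1-t\tau}.
\]
Since $\gamma>a$, the probability measure concentrates at $\tau=1$ as $t\to1$. Hence $m_j(t)\to1$ and $\mathbb E_tZ^j\to(a)_j/(\gamma)_j$ for each $j$.

The harmonic components of $k$ satisfy $\|k_{2j}\|_\infty\le Ce^{-2\delta j}$ for some $\delta>0$. The ratio $(a)_j/(\gamma)_j$ decays only polynomially, so it exceeds $e^{-\delta j}$ for some $j=j_0\ge1$. For $t$ near $1$ and all $j\ge j_0$, Jensen's inequality gives
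\[
m_j(t)\ge\mathbb E_tZ^j\ge(\mathbb E_tZ^{j_0})^{j/j_0}\ge e^{-\delta j}.
\]
Thus the series $g_t=\sum_jk_{2j}/m_j(t)$ converges uniformly and solves the equation in \eqref{deconv}. By dominated convergence, $g_t\to k$ uniformly as $t\to1$. So $g_t>0$ for $t$ close to $1$.
\end{proof}

\subsection{A mean value property}
For $\delta>0$ define
\[
R_\delta\varrho(B')=C_\delta\int\big(\delta-\operatorname{dist}(B,B')\big)_+\,d\varrho(B).
\]
For the point mass at $I$, the function $\cT R_\delta\varrho$ is rotation invariant and homogeneous of degree $2s$. Choose $C_\delta$ so that it equals $|\xi|^{2s}$. By $GL(n,\R)$ invariance,
\begin{equation}\label{mv}
\cT R_\delta\varrho=\cT\varrho
\end{equation}
for every compactly supported signed measure $\varrho$. The integral of the kernel of $R_\delta$ tends to $1$ as $\delta\to0$, so $R_\delta$ is an approximate identity.

For $M>1$ let
\[
\cO=\{B\in\cP:\lambda_{\max}(B)<M\lambda_{\min}(B)\}.
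\]
This is an open convex cone. For a function $H$ on $\cO$ put $\|H\|_\cO=\int(\tr B)^s|H|\,dB$. Then $|\cT H(\xi)|\le\|H\|_\cO|\xi|^{2s}$. Conversely, if $H\ge0$ and $\cT H$ is finite, then $\|H\|_\cO<\infty$, because $(\tr B)^s\le\sum_iB_{ii}^s$.

\begin{lemma}\label{spread}
\leavevmode
\begin{enumerate}
\item Let $\varrho$ be a nonzero positive measure on $\cO$ with $\cT\varrho$ finite. Then $\cT\varrho=\cT H$ for an everywhere positive, lower semicontinuous function $H$ on $\cO$.
\item Given such a function $H$, there is a positive measure $\varrho'$ with finite support in $\cO$, and $\delta>0$, such that $g=R_\delta\varrho'$ satisfies $g\in C_c(\cO)$, $g<H$ and $\|g\|_\cO\ge\frac12\|H\|_\cO$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By countable decomposition we may assume that $\varrho$ has compact support. Let $\mathcal G$ be the set of nonnegative $G\in C_c(\cO)$ with $\cT G=\cT\varrho$. It is nonempty by \eqref{mv}. Let $\cO'$ be the union of the open sets $\{G>0\}$, $G\in\mathcal G$.

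We claim that $\cO'$ is closed in $\cO$. Let $B\in\cO$ be a limit point of $\cO'$, and choose $\delta$ so that the closed ball of radius $2\delta$ about $B$ lies in $\cO$. There are $G\in\mathcal G$ and a nonzero continuous $g$, supported in the open $\delta$-ball about $B$, with $0\le g\le G$. Then $G-g+R_\delta g$ belongs to $\mathcal G$ and is positive at $B$. This proves the claim, so $\cO'=\cO$. Choose $G_1,G_2,\dots\in\mathcal G$ whose positivity sets cover $\cO$, and put $H=\sum2^{-i}G_i$.

(2) By lower semicontinuity there is $g_0\in C_c(\cO)$ with $0\le g_0<H$ and $\|g_0\|_\cO>\frac12\|H\|_\cO$. The function $H-g_0$ has a positive lower bound on each compact subset of $\cO$. Approximate $g_0$ uniformly by $R_\delta g_0$, and then replace the measure $g_0\,dB$ by a Riemann sum.
\end{proof}

\subsection{The coupling error}

\begin{lemma}\label{conerr}
Consider a conic chain whose parameters $B_1,\dots,B_{j+1}$ lie in a compact convex set $\mathcal Z\subset\cO$. Fix $\delta>0$ so that the closed $\delta$-neighborhood $\mathcal Z_\delta$ of $\mathcal Z$ lies in $\cO$. Then $e_j=\cT g$ for a continuous function $g$ supported in $\mathcal Z_\delta$, and $\|g\|_\infty\to0$ as $\eta_j\to0$.
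\end{lemma}

\begin{proof}
We first replace the frequency by a matrix variable. Let $\cK$ be the convex cone generated by $B_1,\dots,B_{j+1}$. Let $\cK^\circ\supset\cP$ be the open cone of symmetric matrices $\Xi$ with $\tr(B_l\Xi)>0$ for all $l\le j+1$. Its closed dual cone is $\cK$. For a finite chain with parameters in $\cK$, replace $\langle B\xi,\xi\rangle$ in \eqref{conic} by $\tr(B\Xi)$, where $\Xi\in\cK^\circ$. Denote the resulting form by $E_\Xi$, its infimum by $F(\Xi)$, and its minimizer by $\varphi=\varphi_\Xi\ge0$. The form is coercive, so $\varphi$ is smooth in $\Xi$. Dilation in $r$ shows that $F$ is homogeneous of degree $s$.

Write $d\lambda=r^{1-2s}dr\,\omega\,d\theta$. Differentiating the equation for $\varphi$ gives, for $u\in\cH_0$,
\[
E_\Xi(\partial_{\Theta_1}\cdots\partial_{\Theta_k}\varphi,u)=-\sum_{i=1}^k\int\tr(B\Theta_i)\,\Big(\prod_{l\ne i}\partial_{\Theta_l}\Big)\varphi\cdot\bar u\,d\lambda .
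\]
The derivatives of $\varphi$ lie in $\cH_0$. Testing with negative parts, we find by induction that $(-1)^k\partial_{\Theta_1}\cdots\partial_{\Theta_k}\varphi\ge0$ when all $\Theta_i\in\cK^\circ$. By the Leibniz rule, $\partial_IF=\int\varphi^2d\lambda$ is completely monotone on $\cK^\circ$.

Hence $\partial_IF$ is the Laplace transform of a unique positive measure on $\cK$. Since $\partial_IF$ is homogeneous of degree $s-1$, this measure has no atom at $0$ and has radial part $\tau^{-s}d\tau$. Integrating out the radial variable, we get
\[
\partial_IF(\Xi)=s\int\tr(B\Xi)^{s-1}d\varrho(B).
\]
Here $\varrho$ is a finite positive measure on $\cK\cap\{\tr B=1\}\subset\mathcal Z$, uniquely determined by $F$.

The function $G(\Xi)=F(\Xi)-\int\tr(B\Xi)^sd\varrho$ is homogeneous of degree $s$, and $\partial_IG=0$. So $G(I)=0$, and
\[
G(\Xi)=G(\Xi+tI)=t^sG(I+\Xi/t)=O(t^{s-1})\qquad(t\to\infty).
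\]
Thus $G=0$, that is,
\begin{equation}\label{rep}
F(\Xi)=\int\tr(B\Xi)^s\,d\varrho(B).
\end{equation}
Taking $\Xi=\xi\xi^T+tI$ and letting $t\downarrow0$ shows that the symbol of the chain is $\cT\varrho$.

Let $\varrho_j$ and $\varrho_{j+1}$ be these measures for the chains with $j$ and $j+1$ rooms, and put
\[
\tilde\varrho=\varrho_{j+1}-\varrho_j-d_sc_{j+1}\delta_{B_{j+1}} .
\]
Then $e_j=\cT\tilde\varrho$. The proof of Lemma \ref{glue}(1) applies without change to $E_\Xi$. It shows that $\int\tr(B\Xi)^sd\tilde\varrho\to0$ as $\eta_j\to0$, for each $\Xi\in\cK^\circ$. Taking $\Xi=I$ bounds the mass of $\varrho_{j+1}$. By weak compactness and the uniqueness of the measure in \eqref{rep}, $\tilde\varrho\to0$ weakly, with bounded total variation. Hence $g=R_\delta\tilde\varrho\to0$ uniformly, and $\cT g=e_j$ by \eqref{mv}.
\end{proof}

\subsection{Completion of the proof}
Clearly (d) implies (a).

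Assume (a). Then \eqref{sector} holds, so by Lemma \ref{holo} the symbol $\psi(\xi)=c\int|\xi\cdot\sigma|^{2s}d\mu(\sigma)$ is real analytic on $\Sp$. For $Q(\tau)=\tau^s$, formula \eqref{FH} gives
\[
q_j=c'(-1)^j\,\frac{\Gamma(j-s)}{\Gamma(j+s+\frac n2)},\qquad c'\ne0 .
\]
These numbers are nonzero and decay polynomially. Since $\mu$ is even, its harmonic components decay exponentially. So $\mu$ has a real analytic density. By Theorem \ref{th1}(1), the kernel of $L$ agrees almost everywhere with a function that is locally bounded away from zero. Hence this density is strictly positive, and (b) holds.

Now assume (b) or (c). Then $\psi=\cT\varrho$ for a positive measure $\varrho$ on $\cO$, if $M$ is large; in case (b) this is Lemma \ref{anal}. We fix $M$ and prove both (c) and (d). By Lemma \ref{spread}(1), $\psi=\cT H_0$ with $H_0$ positive and lower semicontinuous.

Apply Lemma \ref{spread}(2) repeatedly, replacing $H$ by $H-g$ each time. By \eqref{mv}, each step removes from the symbol a finite sum of terms $\langle B\xi,\xi\rangle^s$ with $B\in\cO$. It also at least halves $\|H\|_\cO$. This proves (c).

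For (d) we build a conic chain in batches. At the end of each batch we will have $\psi-\Lambda_j=\cT H_j$, with $H_j$ positive and lower semicontinuous on $\cO$. Given $H_j$, take $\varrho'=\sum_i\alpha_i\delta_{B_i'}$ and $g$ from Lemma \ref{spread}(2). Attach rooms with parameters $B_i'/\tr B_i'$ and masses $\alpha_i(\tr B_i')^s/d_s$. Their symbols add up to $\cT\varrho'=\cT g$.

Let $\mathcal Z\subset\cO$ be the convex hull of all parameters used so far, including the new ones, and fix a neighborhood $\mathcal Z_\delta$ as in Lemma \ref{conerr}. By that lemma, the passages can be chosen successively so that
\[
\Lambda_{j'}=\Lambda_j+\cT g+\cT\tilde g,
\]
where $\tilde g$ is continuous, supported in $\mathcal Z_\delta$, and uniformly as small as we wish. On the compact set $\mathcal Z_\delta$ the function $H_j-g$ has a positive lower bound. So we may arrange that $H_{j'}=H_j-g-\tilde g$ is positive and lower semicontinuous, with $\|H_{j'}\|_\cO\le\frac34\|H_j\|_\cO$.

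It follows that $\Lambda_j\uparrow\psi$. By Lemma \ref{glue}(1),
\[
d_s\sum_jc_j\langle B_j\xi,\xi\rangle^s\le\psi(\xi).
\]
Since $B_j\in\cO$ and $\tr B_j=1$, this gives $\sum c_j<\infty$. Therefore $\omega$ is integrable, and $\sum n_j<\infty$ by \eqref{nj}. By Lemma \ref{glue}(2), the infinite chain has symbol $\psi$. Finally, every $B(\theta)$ lies in $\cO$ and has trace one, so $(nM)^{-1}I\le B(\theta)\le I$. This proves (d) and completes the proof of Theorem \ref{th2}. \qed

\begin{remark}\label{A2}\rm
Every stable symbol is a uniform limit on $\Sp$ of finite sums $\sum\langle B_j\xi,\xi\rangle^s$. Realize one half of such a sum approximately by a finite conic chain whose last room ends at $\pi$. By Lemma \ref{conerr}, the error is uniformly small on $\Sp$. Even reflection in $\theta$ doubles the symbol. Thus every stable operator is approximated by problems of the form (d) on $Y=\R^2\setminus\{0\}$ in which $\omega$ is smooth and positive on the whole circle.
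\end{remark}

\section{The extension formula and the trace inequality: Proof of Theorem \ref{th3}}\label{s7}

Let $|\cdot|_\omega$ be the norm of $L^2(\omega\,d\theta)$. For $u\in\cH$ and $0<r'<r$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{trace}
|u(r,\cdot)-u(r',\cdot)|_\omega^2\le\frac{r^{2s}}{2s}\int_0^r|u_r(t,\cdot)|_\omega^2\,t^{1-2s}dt .
\end{equation}
So $u$ has a trace at $r=0$, which depends continuously on $u$. If the trace vanishes, then \eqref{trace} shows that $\e^{-2}\int_0^\e|u|_\omega^2r^{1-2s}dr\to0$. Cutting off near $r=0$ then shows that $u\in\cH_0$. Hence $\chi+\cH_0$ is the set of functions in $\cH$ with trace $1$.

For $\xi\ne0$ let $\varphi_\xi$ be the minimizer of $E_\xi$ on this set. It is smooth in $\xi$, and $0\le\varphi_\xi\le1$ by truncation. Define $U$ by $\hat U(\xi,\cdot)=\hat f(\xi)\varphi_\xi$. Then $U$ is a bounded weak solution of \eqref{pde}, so it is smooth. It has trace $f$ by dominated convergence.

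Consider the flux
\[
\Phi_\xi(r)=-r^{1-2s}\int_0^\pi\partial_r\varphi_\xi\,\omega\,d\theta .
\]
Testing the equation with functions of $r$ alone gives
\[
\Phi_\xi'(r)=-r^{1-2s}\int_0^\pi\langle B\xi,\xi\rangle\varphi_\xi\,\omega\,d\theta\le0 .
\]
We may take $\chi$ to be a compactly supported function of $r$. Then
\[
\psi(\xi)=E_\xi(\varphi_\xi,\chi)=-\int_0^\infty(\Phi_\xi\chi)'\,dr=\Phi_\xi(0+).
\]
Also $\Phi_\xi\ge0$. Otherwise $\Phi_\xi\le-c<0$ for large $r$, and $\int\varphi_\xi\,\omega\,d\theta$ would be unbounded. Thus $0\le\Phi_\xi(r)\uparrow\psi(\xi)$ as $r\downarrow0$. The formula for $Lf$ follows from Plancherel's theorem and dominated convergence.

Finally, let $V$ have finite energy and trace $f$. By \eqref{trace} integrated in $x$, we have $V(\cdot,r,\cdot)\in L^2(dx\,\omega d\theta)$. For almost every $\xi$, the function $\hat V(\xi,\cdot)$ lies in $\cH$ and has trace $\hat f(\xi)$. So $\hat V(\xi,\cdot)-\hat U(\xi,\cdot)\in\cH_0$, and
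\[
E_\xi\big(\hat V(\xi,\cdot)\big)=\psi(\xi)|\hat f(\xi)|^2+E_\xi\big(\hat V(\xi,\cdot)-\hat U(\xi,\cdot)\big).
\]
Integrating in $\xi$ gives the inequality, with equality exactly when $V=U$. \qed

\end{document}
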